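\documentclass[11pt]{amsart}

\usepackage[colorlinks=true,citecolor=black!60!green,linkcolor=black!60!red]{hyperref}
\usepackage[text={6.1in,8.5in},centering]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}

\makeatletter
\newtheorem*{rep@theorem}{\rep@title}
\newcommand{\newreptheorem}[2]{%
\newenvironment{rep#1}[1]{%
 \def\rep@title{#2 \ref{##1}}%
 \begin{rep@theorem}}%
 {\end{rep@theorem}}}
\makeatother

\newtheorem{thm}{Theorem}
\newreptheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\inte}{int}
\newcommand{\ph}{\varphi}
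\newcommand{\epsi}{\varepsilon}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}

\begin{document}
\title{On open quasiregularly elliptic manifolds and the Picard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A manifold is quasiregularly elliptic if it receives a nonconstant quasiregular map from the Euclidean space of the same dimension. We show that an open manifold with this property, for any Riemannian metric and any distortion, has identically vanishing intersection pairing. This leads to a solution of the Picard problem for closed targets of dimension at least three. When the universal cover is a closed rational homology sphere, every finite set is omitted by some nonconstant entire quasiregular map; in all other cases, every such map is onto. If the target has real cohomology in an intermediate degree, no value is even deficient. We also obtain a sharp bound on the cohomology of quasiregularly elliptic manifolds with cylindrical ends, and we decide quasiregular ellipticity for manifolds with spherical ends and for simply connected $4$-manifolds with one cylindrical end.
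\end{abstract}
\maketitle

\section{Introduction}
The theory of quasiregular maps out of $\RR^n$ has two well-known kinds of rigidity theorem. Rickman's Picard theorem \cite{Rick80} limits the number of points that a map to the sphere can miss. The theorems of Bonk and Heinonen \cite{BH}, Prywes \cite{Pry}, and Heikkil\"a and Pankka \cite{HP} limit the cohomology of a closed target. In this paper we show that the two phenomena interact in a strong way: a single nonzero intersection number in the target forces the map to miss nothing at all. In particular, the target must be compact.

This gives a cohomological obstruction for open manifolds which depends on neither the metric nor the distortion. We prove that it is the only obstruction for simply connected manifolds with spherical ends, and we find the one further condition needed for simply connected $4$-manifolds with a cylindrical end. We do not know whether it is the only obstruction for simply connected open manifolds of finite type in general. Nor do we address the questions about closed manifolds raised by Manin and Prywes in \cite{MP}; our starting point is their discussion of the open case.

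\subsection{Definitions and their motivations}
Manifolds are smooth, connected and oriented, of dimension $n \geq 2$ unless they occur as boundaries. Cohomology has real coefficients unless others are specified.

A continuous map $f$ from a domain in $\RR^n$ to a Riemannian $n$-manifold $M$ is \emph{$K$-quasiregular} if it lies in $W^{1,n}_{\mathrm{loc}}$ and $|Df|^n \leq KJ_f$ almost everywhere. We call $M$ \emph{quasiregularly elliptic} if there is a nonconstant quasiregular map $\RR^n \to M$. Since such a map lifts to covers, all covers of $M$ share this property. When $M$ is open, the property depends on the metric. Following \cite{PaRa,PaRaWu}, one may therefore ask the topological question of whether $M$ is quasiregularly elliptic for \emph{some} metric.

The \emph{intersection pairing} of $M$ is the collection of bilinear maps
\[H^j_c(M) \times H^{n-j}_c(M) \to \RR, \qquad ([\alpha],[\beta]) \mapsto \int_M \alpha \wedge \beta, \qquad 0<j<n.\]
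By Poincar\'e duality, it is trivial if and only if all the maps $H^j_c(M) \to H^j(M)$ with $0<j<n$ are zero. A closed manifold has trivial intersection pairing exactly when it is a rational homology sphere.

An end of $M$ is \emph{cylindrical}, with \emph{cross-section} a closed manifold $\Sigma$, if it has a neighborhood which is quasiconformally diffeomorphic to the Riemannian product $\Sigma \times [0,\infty)$. Since the definition is conformally invariant, it covers punctures in closed manifolds, conical ends, and cusps of finite-volume hyperbolic manifolds.

\subsection{Obstructions for open manifolds}
For closed manifolds, the main restrictions are the following.
\begin{thm}[{Heikkil\"a--Pankka \cite{HP}, Manin--Prywes \cite{MP}}] \label{thm:closed}
  If $M$ is a closed quasiregularly elliptic $n$-manifold, then the ring $H^*(M)$ embeds in $\Lambda^*\RR^n$, and $\pi_1(M)$ is virtually abelian.
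\end{thm}
For open manifolds with arbitrary metrics, the published obstructions we know of are of two types. Pankka and Rajala \cite{PaRa} bound the growth of finitely generated subgroups of $\pi_1(M)$. The other is a generalization of Rickman's theorem:
\begin{thm}[{Holopainen--Rickman \cite{HoR1,HoR2}}] \label{thm:ends}
  A quasiregularly elliptic manifold has finitely many ends.
\end{thm}
Neither of these says anything about a simply connected manifold with one end. By analogy with Theorem \ref{thm:closed}, one might expect a bound on the rank of the intersection pairing. Our main result is that the rank is zero.
\begin{thm} \label{thm:main}
  Every open quasiregularly elliptic manifold has trivial intersection pairing.
\end{thm}
Thus no metric makes an open manifold quasiregularly elliptic if it contains two closed oriented submanifolds of positive dimension with nonzero intersection number. Examples include the punctured manifolds $\CC P^2 \setminus \{\mathrm{pt}\}$ and $(S^2 \times S^2) \setminus \{\mathrm{pt}\}$, although $\CC P^2$ and $S^2 \times S^2$ are quasiregularly elliptic. Others are the tangent bundles of even-dimensional spheres, and all open $4$-manifolds with nonzero intersection form.

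The proof compares two descriptions of one measure, the scaling limit of the distribution of preimages of a fixed compact set. As in \cite{Pry,HP,MP}, a nontrivial intersection pairing makes this measure a wedge product of two limiting forms, so it is absolutely continuous. On the other hand, if the target is not compact, then the measure is the divergence of the flux of a nonnegative potential. We show that the flux is negligible near almost every point where the limiting forms are nonzero, and this forces the measure to be zero.

The use of potentials in this setting goes back to Eremenko and Lewis \cite{EL}; see also Bonk and Poggi-Corradini \cite{BPC}. The last step is a nonlinear relative of the fact that the Laplacian of a function has no absolutely continuous part on a level set; compare \cite{APR}.

When the ends are cylindrical, they are restricted as well.
\begin{thm} \label{thm:cyl}
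  If a quasiregularly elliptic manifold has a cylindrical end with cross-section $\Sigma$, then $\Sigma \times S^1$ is quasiregularly elliptic.
\end{thm}
Together, the two theorems extend Theorem \ref{thm:closed} to this class of open manifolds.
\begin{cor} \label{cor:betti}
  Let $M$ be a quasiregularly elliptic $n$-manifold with $p \geq 1$ ends, all of them cylindrical. Then the ring $H^*(M)$ embeds in the direct sum of $p$ copies of $\Lambda^*\RR^{n-1}$, and
  \[\dim H^*(M) \leq 2^{n-2}p.\]
  The fundamental group of each cross-section is virtually abelian.
\end{cor}
Equality holds for $T^{n-1} \times \RR$.

\subsection{The Picard theorem for closed targets}
In dimensions $n \geq 3$, the number of values omitted by an entire $K$-quasiregular map to $S^n$ is bounded in terms of $n$ and $K$, but not in terms of $n$ alone:
\begin{thm}[{Rickman \cite{Rick85} for $n=3$, Drasin--Pankka \cite{DP}}] \label{thm:DP}
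  For $n \geq 3$, the complement of any finite set in the round $S^n$ is quasiregularly elliptic.
\end{thm}
We determine what happens for every other closed target. The answer is all or nothing.
\begin{thm} \label{thm:picard}
  Let $N$ be a closed Riemannian manifold of dimension $n \geq 3$. If the universal cover of $N$ is a closed rational homology sphere, then every finite subset of $N$ is omitted by some nonconstant quasiregular map $\RR^n \to N$. Otherwise, every nonconstant quasiregular map $\RR^n \to N$ is surjective.
\end{thm}
In the presence of cohomology, much more than surjectivity is true. For a map $f:\RR^n \to N$, let $n(y,r)$ be the number of preimages of $y$ in the ball $B(0,r)$, counted with multiplicity, and let $A(r)$ be its average over $y \in N$.
\begin{thm} \label{thm:defect}
  Let $N$ be a closed manifold which is not a rational homology sphere, and let $f:\RR^n \to N$ be a nonconstant quasiregular map. Then
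  \[\min_{y \in N} n(y,r) \geq (1-o(1))A(r)\]
  as $r \to \infty$ outside a set of finite logarithmic measure.
\end{thm}
Mattila and Rickman \cite{MR} proved an estimate of this kind for all closed targets, after averaging in $y$ against a sufficiently diffuse measure. The point here is that no averaging is needed and there are no exceptional values.

\subsection{Construction of open quasiregularly elliptic manifolds}
We prove two converses. Call a closed manifold \emph{rationally spherical} if its universal cover is a closed rational homology sphere. Spherical space forms are the basic examples.
\begin{thm} \label{thm:spherical}
  Let $W$ be a compact manifold of dimension $n \geq 3$ with nonempty boundary, all of whose boundary components are rationally spherical. The following are equivalent:
  \begin{enumerate}[(i)]
  \item The interior of $W$ is quasiregularly elliptic for some metric.
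  \item It is quasiregularly elliptic for a metric which is a product on collars of the boundary components, with each collar of infinite length.
  \item The universal cover $\widetilde W$ is compact, and $H^j(\widetilde W)=0$ for $0<j<n-1$.
  \end{enumerate}
\end{thm}
The second converse is an open counterpart of the classification of closed simply connected $4$-manifolds in \cite{HP}. It applies to every smooth structure.
\begin{thm} \label{thm:4D}
  Let $M$ be a simply connected open $4$-manifold with a single end, which is cylindrical with cross-section $\Sigma$. Then $M$ is quasiregularly elliptic if and only if its intersection form is zero and $\Sigma$ is finitely covered by $S^3$, $S^2 \times S^1$ or $T^3$.
\end{thm}
\begin{ex}
  Attach a $2$-handle to $D^4$ along a knot with framing $k$, and add a cylindrical end. The result is quasiregularly elliptic exactly when $k=0$ and the knot is trivial or a trefoil. Indeed, the intersection form is $\langle k \rangle$. By Gabai's work \cite{Gab}, zero surgery on a nontrivial knot is irreducible, and it is a torus bundle only for the trefoils, where it is flat, and the figure eight knot, where it is not.
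\end{ex}
Both theorems are proved by constructing branched covers, starting from the maps of Theorem \ref{thm:DP} in one case and from $T^3 \times \RR$ in the other.

\subsection{Are open elliptic manifolds quasiregularly elliptic?}
Gromov \cite[2.41]{GrMS} calls $M$ \emph{elliptic} if there is a Lipschitz map $f:\RR^n \to M$ with
\[\limsup_{R \to \infty} R^{-n}\int_{B(0,R)} f^*d\vol_M>0.\]
Manin and Prywes \cite{MP} found open subsets of the sphere which are elliptic but admit no quasiregularly elliptic metric. These have infinitely many ends, and Theorem \ref{thm:ends} supplies the obstruction. In fact one puncture is enough to separate the two notions, because ellipticity does not see it:
\begin{prop} \label{prop:punctured}
  Let $N$ be a closed simply connected elliptic manifold of dimension $n \geq 3$, and let $F \subset N$ be finite. Then $N \setminus F$, with the restricted metric, is elliptic.
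\end{prop}
By Theorem \ref{thm:main}, the simply connected one-ended manifolds $(S^2 \times S^{n-2}) \setminus \{\mathrm{pt}\}$, $n \geq 4$, are therefore elliptic but not quasiregularly elliptic in any metric.

\subsection{Key examples for future work}
Two examples show what is missing from a full classification.
\begin{enumerate}
\item The manifold $(\#^4\CC P^2) \times \RR^2$ has trivial intersection pairing, but by Theorems \ref{thm:cyl} and \ref{thm:closed} it is not quasiregularly elliptic when the end is cylindrical. Is it quasiregularly elliptic for some other metric?
\item The manifold $(S^2 \times \RR^2) \setminus \{\mathrm{pt}\}$ with two cylindrical ends passes every test in this paper, but our constructions do not apply to it. Is it quasiregularly elliptic?
\end{enumerate}

\section{Proof of the cohomological obstruction} \label{S:main}
In this section we prove one estimate, Theorem \ref{thm:cover}, from which Theorems \ref{thm:main} and \ref{thm:defect} both follow. It says that every point of the target is covered at least as often as an average point of a fixed compact set, up to a small error.

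We use the following standard facts; see \cite{RickBook} and \cite[Ch.~14]{HKM}. A nonconstant quasiregular map $f$ is open and discrete, and its local index $i(x,f)$ is positive. If $\ph$ is continuous with compact support in the domain, then
\[f_*\ph(y)=\sum_{f(x)=y} i(x,f)\ph(x)\]
is continuous in $y$, and $\int \ph\,f^*\omega=\int_M (f_*\ph)\,\omega$ for every bounded $n$-form $\omega$. Pullback by $f$ commutes with $d$ on smooth forms. By approximation, the same holds for $(n-1)$-forms which are Lipschitz, or continuous with continuous weak differential.

Fix a compact connected domain $D \subseteq M$ with smooth boundary, taking $D=M$ if $M$ is closed. Let $\nu$ be the volume form of $D$, normalized to have integral $1$ and extended by zero. For a $K$-quasiregular map $f$, write $\mu_f$ for the measure $f^*\nu$. If $\eta$ is a bounded $j$-form supported in $D$, then quasiregularity gives
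\begin{equation} \label{eq:pullback}
  |f^*\eta|^{n/j}\,dx \leq C(\eta,K)\,\mu_f.
\end{equation}

\subsection{Preliminaries}
The three lemmas in this subsection are well known, and we include the short proofs for convenience.
\begin{lem} \label{lem:compare}
  Let $\omega$ be a smooth $n$-form of integral $1$ supported in $\inte D$. Then for every smooth compactly supported function $\psi$ on the domain of $f$,
  \[\left|\int \psi\,f^*\omega-\int \psi\,d\mu_f\right| \leq C(\omega,K)\,\|\nabla\psi\|_n\,\mu_f(\supp\nabla\psi)^{\frac{n-1}{n}}.\]
\end{lem}
\begin{proof}
  We can write $\omega-\nu=d\tau$, where $\tau$ is Lipschitz and vanishes outside $D$. Integrate by parts, then apply H\"older's inequality and \eqref{eq:pullback}.
\end{proof}

\begin{lem} \label{lem:iterate}
  There is an $\epsi_n>0$ with the following property. If $\mu$ is a Radon measure on $\RR^n$ and there is a $C$ such that $\mu(\frac12B) \leq \epsi_n\mu(B)+C$ for all balls $B$, then $\mu(\RR^n)<\infty$.
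\end{lem}
\begin{proof}
  Fix a ball $B_0$, and let $S$ be the supremum of $\mu(B)$ over balls with $2B \subseteq B_0$. Such a $B$ is covered by a number $k=k(n)$ of balls $B'$ with $4B' \subseteq B_0$, and each of these has $\mu(B') \leq \epsi_nS+C$. With $\epsi_n=1/(2k)$ we get $S \leq 2kC$, independently of $B_0$.
\end{proof}

From now on, when $M$ has nontrivial intersection pairing, we choose $D$ so that its interior contains the supports of closed forms $\alpha$ and $\beta$, of degrees $j$ and $n-j$, with $0<j<n$ and $\int_M \alpha \wedge \beta=1$. We also need the Poincar\'e lemma of Iwaniec and Lutoborski \cite{IL}: for $1<p<\infty$, a closed $L^p$ form of positive degree on the unit ball has a primitive whose $W^{1,p}$ norm is bounded by a constant times the $L^p$ norm of the form.

\begin{lem} \label{lem:infinite}
  Let $f:\RR^n \to M$ be a nonconstant quasiregular map. Then the image of $f$ is dense. If $M$ has nontrivial intersection pairing, then $\mu_f(\RR^n)=\infty$.
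\end{lem}
\begin{proof}
  Let $\psi$ be a cutoff function which is $1$ on $B(0,1)$ and supported in $B(0,2)$, and let $\psi_R(x)=\psi(x/R)$. The norm $\|\nabla\psi_R\|_n$ does not depend on $R$. So if $\mu_f$ is finite, Lemma \ref{lem:compare} shows that for each $\omega$ as in that lemma,
  \begin{equation} \label{eq:total}
    \lim_{R \to \infty}\int \psi_R\,f^*\omega=\mu_f(\RR^n).
  \end{equation}

  Suppose that $f$ misses an open set. Choose $D$ to contain a ball in this set and a ball in the image, and choose $\omega$ supported in the first ball. By Lemma \ref{lem:compare}, $\mu_f(\frac12B) \leq C\mu_f(B)^{(n-1)/n}$ for all balls $B$. Then $\mu_f$ is finite by Lemma \ref{lem:iterate} and zero by \eqref{eq:total}, which is a contradiction.

  Now suppose that the pairing is nontrivial and $\mu_f$ is finite. By \eqref{eq:pullback}, $f^*\alpha \in L^{n/j}(\RR^n)$ and $f^*\beta \in L^{n/(n-j)}(\RR^n)$. On $B(0,2R)$ we have $f^*\alpha=d\xi$ with $\|\xi\|_{n/j} \leq CR$. Therefore
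  \[\left|\int \psi_R\,f^*(\alpha \wedge \beta)\right|=\left|\int d\psi_R \wedge \xi \wedge f^*\beta\right| \leq C\|f^*\beta\|_{L^{n/(n-j)}(\RR^n \setminus B(0,R))} \to 0.\]
  By \eqref{eq:total}, $\mu_f=0$. This is impossible since the image is open and dense.
\end{proof}

\subsection{A flux estimate}
We will work with pairs consisting of a function $U$ and a vector field $\sigma$, its \emph{flux}, which satisfy
\begin{equation} \label{eq:structure}
  |\nabla U|^n \leq K\,\sigma \cdot \nabla U \qquad\text{and}\qquad |\sigma|^{\frac{n}{n-1}} \leq K\,\sigma \cdot \nabla U.
\end{equation}
The next lemma says that if $U$ is nonnegative and nearly zero on most of a ball, then very little flux can pass through that ball. It is important that we assume no bound on the negative part of $\dv\sigma$ and that the constants do not involve $\sup U$.
\begin{lem} \label{lem:flux}
  Let $U \geq 0$ be a bounded function in $W^{1,n}(B_{2r})$, and let $\sigma \in L^{n/(n-1)}(B_{2r};\RR^n)$ satisfy \eqref{eq:structure}. Suppose that $\dv\sigma$ is integrable and that its positive part has integral at most $m$, where $m>0$. Write $T=m^{1/(n-1)}$. Then the following hold on the concentric ball $B_r$, with $C=C(n,K)$.
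  \begin{enumerate}[(i)]
  \item For $0<\kappa \leq 1$,
    \[\int_{B_r} \frac{\sigma \cdot \nabla U}{(\kappa T+U)^n} \leq C\kappa^{1-n}.\]
  \item If $0<\theta \leq \frac12$ and $|\{U>\theta T\} \cap B_r| \leq \theta|B_r|$, then
    \[\int_{B_r}|\sigma| \leq C\theta^{\frac{1}{2n}}\,rm.\]
  \end{enumerate}
\end{lem}
\begin{proof}
  By scaling we may assume $r=m=1$. Let $\zeta$ be a cutoff function which is $1$ on $B_1$ and supported in $B_2$, and set
  \[I=\int \zeta^n\frac{\sigma \cdot \nabla U}{(\kappa+U)^n}.\]
  Integrate $\dv\sigma$ against the nonnegative function $\zeta^n(\kappa+U)^{1-n}$. Using H\"older's inequality and \eqref{eq:structure}, we get
  \[(n-1)I \leq \kappa^{1-n}+n\int \zeta^{n-1}|\nabla\zeta|\frac{|\sigma|}{(\kappa+U)^{n-1}} \leq \kappa^{1-n}+CI^{\frac{n-1}{n}}.\]
  This proves (i).

  For (ii), we treat small and large values of $U$ separately. By (i) with $\kappa=\theta$,
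  \[\int_{\{U \leq \theta\} \cap B_1}|\sigma|^{\frac{n}{n-1}} \leq C(2\theta)^n\theta^{1-n} \leq C\theta,\]
  so the integral of $|\sigma|$ over this set is at most $C\theta^{(n-1)/n}$.

  By (i) with $\kappa=1$, the gradient of $\log(1+U)$ is bounded in $L^n(B_1)$. This function is at most $\log 2$ on half of $B_1$, so by the Poincar\'e inequality it is bounded in $W^{1,n}(B_1)$. Trudinger's inequality \cite{Tru} now bounds $\int_{B_1}(1+U)^q$ in terms of $n$, $K$ and $q$, for every $q<\infty$. Writing $E=\{U>\theta\} \cap B_1$, we conclude that
  \begin{align*}
    \int_E|\sigma| &\leq \biggl(\int_{B_1}\frac{|\sigma|^{\frac{n}{n-1}}}{(1+U)^n}\biggr)^{\frac{n-1}{n}}\biggl(\int_E(1+U)^{n(n-1)}\biggr)^{\frac1n} \\
    &\leq C|E|^{\frac{1}{2n}}\biggl(\int_{B_1}(1+U)^{2n(n-1)}\biggr)^{\frac{1}{2n}} \leq C\theta^{\frac{1}{2n}}. \qedhere
  \end{align*}
\end{proof}

\subsection{The covering estimate}
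\begin{thm} \label{thm:cover}
  Let $M$ be an open or closed Riemannian $n$-manifold with nontrivial intersection pairing, and let $D$ be as above. Given $K$, a ball $B \subset \RR^n$, a nonnegative function $\ph \in C_c^\infty(B)$, and $\epsi>0$, there is a constant $C$ such that
  \[f_*\ph(y) \geq \int \ph\,d\mu_f-\epsi\mu_f(B)-C\]
  for every nonconstant $K$-quasiregular map $f:B \to M$ and every $y \in M$.
\end{thm}
The constant is unchanged if $B$ and $\ph$ are moved by an orientation-preserving similarity of $\RR^n$.
\begin{proof}
  After shrinking $B$ slightly, we need only consider maps which are quasiregular on a neighborhood of $\overline B$. If the statement fails, then there are such maps $f_i$ and points $y_i$ with
  \begin{equation} \label{eq:fails}
    (f_i)_*\ph(y_i)<\int \ph\,d\mu_{f_i}-\epsi A_i-i, \qquad\text{where } A_i=\mu_{f_i}(B).
  \end{equation}
  In particular, $A_i \to \infty$. We pass to subsequences freely. Thus we assume that $\mu_{f_i}/A_i$ converges weakly to a measure $\mu$ on $B$, and that $y_i$ either converges to a point $y_\infty$ or leaves every compact set. In the first case, we subtract from $\alpha$ the differential of a cut-off local primitive, so that $\alpha$ vanishes near $y_\infty$ and is still supported in $\inte D$.

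  \subsubsection*{Step 1: the limit measure is absolutely continuous}
  By Lemma \ref{lem:compare}, for every smooth $n$-form $\omega$ of integral $1$ supported in $\inte D$,
  \begin{equation} \label{eq:equid}
    A_i^{-1}f_i^*\omega \to \mu
  \end{equation}
  in the sense of distributions. By \eqref{eq:pullback}, the closed forms
  \[a_i=A_i^{-j/n}f_i^*\alpha \qquad\text{and}\qquad b_i=A_i^{-(n-j)/n}f_i^*\beta\]
  are bounded in $L^{n/j}(B)$ and $L^{n/(n-j)}(B)$, respectively. Let $a$ and $b$ be their weak limits. We can write $a_i=d\xi_i$ with $\xi_i$ bounded in $W^{1,n/j}(B)$, and so assume that $\xi_i$ converges strongly in $L^{n/j}(B)$. For a test function $\psi$ we have
  \[\int \psi\,a_i \wedge b_i=-\int d\psi \wedge \xi_i \wedge b_i,\]
  and it follows that $a_i \wedge b_i \to a \wedge b$ in the sense of distributions. Applying \eqref{eq:equid} to $\omega=\alpha \wedge \beta$ gives
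  \begin{equation} \label{eq:ac}
    \mu=a \wedge b.
  \end{equation}

  \subsubsection*{Step 2: potentials}
  Fix a smooth nonnegative $n$-form $\nu_0$ of integral $1$, supported in a small ball in $\inte D$ which avoids $y_\infty$. Since $(f_i)_*\ph$ is continuous, there is a smooth nonnegative $n$-form $\rho_i$ of integral $1$, supported so close to $y_i$ that
  \begin{equation} \label{eq:rho}
    \int \ph\,f_i^*\rho_i \leq (f_i)_*\ph(y_i)+1.
  \end{equation}
  We also require these supports to shrink to $y_\infty$, or to leave every compact set.

  Let $M_i \subseteq M$ be a compact connected smooth domain whose interior contains $D$, $f_i(\overline B)$ and $\supp\rho_i$. The functional
  \[\frac1n\int_{M_i}|dG|^n-\int_{M_i}G\,(\rho_i-\nu_0)\]
  on $W^{1,n}(M_i)$ is invariant under adding constants, and by the Poincar\'e inequality it has a minimizer $G_i$. This is $C^1$ in the interior of $M_i$ \cite{Tol}. The $(n-1)$-form $\tau_i=|dG_i|^{n-2}\,{*dG_i}$ is continuous there and satisfies
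  \[d\tau_i=\nu_0-\rho_i, \qquad dG_i \wedge \tau_i=|dG_i|^n\,d\vol_M.\]

  Normalize $G_i$ so that its minimum on $\supp\nu_0$ is zero. Testing the Euler--Lagrange equation with $G_i^-=\max(-G_i,0)$ gives $\int|dG_i^-|^n=-\int G_i^-\rho_i \leq 0$. Hence $G_i \geq 0$.

  There is a connected open set $O$, relatively compact in $\inte D$, which contains $\supp\alpha \cup \supp\nu_0$ and whose closure avoids $y_\infty$. For large $i$, the function $G_i$ is a nonnegative solution on $O$ of the $n$-Laplace equation with the fixed bounded right-hand side given by $\nu_0$, and it vanishes at a point of $\supp\nu_0$. Serrin's Harnack inequality \cite{Ser} gives $\max G_i \leq C(\min G_i+1)$ on compact subsets of $O$. Therefore
  \begin{equation} \label{eq:Gbound}
    0 \leq G_i \leq C \quad\text{on }\supp\alpha,
  \end{equation}
  with $C$ independent of $i$.

  Now define $U_i=A_i^{-1/(n-1)}\,G_i \circ f_i$, and let $\sigma_i$ be the vector field on $B$ corresponding to the $(n-1)$-form $A_i^{-1}f_i^*\tau_i$. Then
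  \[\sigma_i \cdot \nabla U_i=A_i^{-n/(n-1)}\,(|dG_i|^n \circ f_i)\,J_{f_i},\]
  so the pair $(U_i,\sigma_i)$ satisfies \eqref{eq:structure} by quasiregularity. Moreover,
  \[\dv\sigma_i=\mu_i-\lambda_i, \qquad\text{where } \mu_i=A_i^{-1}f_i^*\nu_0 \geq 0 \text{ and } \lambda_i=A_i^{-1}f_i^*\rho_i \geq 0.\]
  The $\mu_i$ have bounded mass, and by \eqref{eq:equid} they converge weakly to $\mu$. By \eqref{eq:fails} and \eqref{eq:rho}, the $\lambda_i$ are locally bounded on the open set $\Omega=\{\ph>0\}$. So we may assume that they converge weakly there to a Radon measure $\lambda$, and then
  \begin{equation} \label{eq:gap}
    \int_\Omega \ph\,d\lambda \leq \int_\Omega \ph\,d\mu-\epsi.
  \end{equation}
  We will contradict this by showing that $\lambda \geq \mu$ on $\Omega$.

  \subsubsection*{Step 3: the limit potential vanishes where $\mu$ lives}
  By Lemma \ref{lem:flux}(i), the functions $V_i=\min(U_i,1)$ are bounded in $W^{1,n}_{\mathrm{loc}}(B)$. So we may assume that they converge to a function $V$ in $L^q_{\mathrm{loc}}(B)$ for every $q<\infty$. Then $V_ia_i \to Va$ in the sense of distributions. On the other hand, by \eqref{eq:Gbound},
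  \[|V_ia_i| \leq CA_i^{-1/(n-1)}|a_i|,\]
  which tends to zero in $L^{n/j}(B)$. Hence $Va=0$ almost everywhere. By \eqref{eq:ac}, $V=0$ at $\mu$-almost every point.

  \subsubsection*{Step 4: comparing densities}
  Since $\mu$ is absolutely continuous, $\mu$-almost every $x \in \Omega$ has the following properties: it is a Lebesgue density point of $\{V=0\}$; the measure $\mu$ has a positive finite derivative $\mu'(x)$; and the measure $\lambda$ has a finite derivative $\lambda'(x)$. Fix such a point and a number $0<\theta \leq \frac12$.

  Choose $r$ so small that $\overline{B(x,2r)} \subset \Omega$, that $m=2\mu(B(x,2r))$ is less than $1$, and that $V=0$ outside a subset of $B(x,r)$ of relative measure less than $\theta$. For large $i$, we have $\mu_i(B(x,2r)) \leq m$. Since $V_i \to V$ in measure, the hypothesis of Lemma \ref{lem:flux}(ii) also holds for $U_i$ on $B(x,r)$ when $i$ is large.

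  Fix a nonnegative radial function $\psi \in C_c^\infty(B(0,1))$ of integral $1$, and let $\psi_r(z)=\psi((z-x)/r)$. The lemma gives
  \[\left|\int \psi_r\,d\lambda-\int \psi_r\,d\mu\right|=\lim_{i \to \infty}\left|\int \sigma_i \cdot \nabla\psi_r\right| \leq C\theta^{\frac{1}{2n}}\mu(B(x,2r)).\]
  Divide by $r^n$ and let $r \to 0$, to get $|\lambda'(x)-\mu'(x)| \leq C\theta^{1/(2n)}\mu'(x)$. As $\theta$ is arbitrary, $\lambda'(x)=\mu'(x)$. So the absolutely continuous part of $\lambda$ is at least $\mu$ on $\Omega$, contradicting \eqref{eq:gap}.
\end{proof}

\section{Consequences of the covering estimate}

\subsection{Compactness and deficient values}
\begin{repthm}{thm:main}
  Every open quasiregularly elliptic manifold has trivial intersection pairing.
\end{repthm}
\begin{proof}
  Suppose that $M$ is open, its pairing is nontrivial, and $f:\RR^n \to M$ is nonconstant and quasiregular. Let $B$ be any ball and let $\ph$ be a standard cutoff function which is $1$ on $\frac12B$ and supported in $B$. The compact set $f(\supp\ph)$ misses some $y \in M$, and then $f_*\ph(y)=0$. By Theorem \ref{thm:cover},
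  \[\mu_f(\tfrac12B) \leq \epsi_n\mu_f(B)+C,\]
  with $C$ independent of $B$. Lemma \ref{lem:iterate} shows that $\mu_f$ is finite, contradicting Lemma \ref{lem:infinite}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:defect}]
  Here $D=N$ and $A(r)=\mu_f(B(0,r))$. This function is continuous and increasing, and it is unbounded by Lemma \ref{lem:infinite}.

  Fix a nonnegative $\ph \in C_c^\infty(\RR^n)$ whose integer translates sum to $1$, and a ball containing its support. Rescale this partition of unity by the factor $\delta r$, where $\delta$ is small, and apply Theorem \ref{thm:cover} to each piece whose ball lies in $B(0,r)$. There are $O(\delta^{-n})$ such balls, and they have bounded overlap. Summing, we get for every $y \in N$ and $\epsi>0$ that
  \[n(y,r) \geq A\bigl((1-c\delta)r\bigr)-c\,\epsi A(r)-C(\epsi)\delta^{-n},\]
  where $c$ depends only on $n$ and $\ph$.

  Define $r_k$ by $A(r_k)=e^{\sqrt k}$, and let $\delta_k=e^{-\sqrt k/(2n)}$. The union over large $k$ of the intervals $[r_k,r_k/(1-c\delta_k)]$ has finite logarithmic measure. If $r \in [r_k,r_{k+1}]$ lies outside this union, we take $\delta=\delta_k$ and obtain
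  \[n(y,r) \geq e^{\sqrt k}-c\,\epsi A(r)-C(\epsi)e^{\sqrt k/2}.\]
  Since $e^{\sqrt k}/A(r) \to 1$ and $\epsi$ is arbitrary, this proves the theorem.
\end{proof}

\subsection{Cylindrical ends}
The idea behind Theorem \ref{thm:cyl} is that a map must wrap around an end as often as it covers the compact part. If $\Sigma \times S^1$ were not quasiregularly elliptic, then the map could carry only a bounded amount of energy on each ball sent into the end, and this is not enough.

We use the rescaling principle of Miniowitz \cite{Mini}, in the form for closed targets given in \cite[\S2]{BH}: if a closed manifold is not quasiregularly elliptic, then the $K$-quasiregular maps to it from the unit ball form an equicontinuous family. Combined with the Caccioppoli inequality in charts, this bounds the integral of $|Df|^n$ over the ball of half the radius, uniformly over the family.

\begin{proof}[Proof of Theorem \ref{thm:cyl}]
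  Suppose that $f:\RR^n \to M$ is nonconstant and $K$-quasiregular, but $\Sigma \times S^1$ is not quasiregularly elliptic. After a quasiconformal change of metric, $M$ contains an isometric copy of $\Sigma \times [0,\infty)$ as a neighborhood of the end. Let $t$ be the coordinate on the second factor, extended by zero to the rest of $M$. Set
  \[\tau=\min(t,1)\,d\vol_\Sigma, \qquad \mu=f^*d\tau, \qquad u=\min(t,1) \circ f.\]
  Thus $\mu$ is the pullback of the volume of the band $\Sigma \times [0,1]$, and $|\nabla u|^n\,dx \leq K\mu$. By Lemma \ref{lem:infinite}, $\mu \neq 0$. After precomposing $f$ with the Zorich map (for $n=2$, the exponential), which takes every nonzero value infinitely often, we may assume that $\mu(\RR^n)=\infty$.

  We claim that there are $\epsi_0>0$ and $C$ such that for every ball $B$ of radius $\ell$,
  \begin{equation} \label{eq:light}
    \mu(4B)<\epsi_0 \quad\Longrightarrow\quad \int_B|f^*\tau| \leq C\ell.
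  \end{equation}
  By Morrey's inequality on spheres, if $\epsi_0$ is small then there is a concentric ball $B'$ between $2B$ and $4B$ such that $u$ oscillates by less than $\frac13$ on $\partial B'$. So $f(\partial B')$ misses $\Sigma \times J$, where $J$ is either $(0,\frac13)$, with $u>\frac13$ on $\partial B'$, or $(\frac23,1)$, with $u<\frac23$ on $\partial B'$. Since $f$ is open, $f(B')$ either contains $\Sigma \times J$ or is disjoint from it. The former is ruled out by taking $\epsi_0<\frac13\vol\Sigma$.

  There are therefore two cases. If $u \geq \frac13$ on $B'$, then $f$ maps $2B$ into $\Sigma \times \RR$, which covers $\Sigma \times S^1$, and the rescaling principle gives $\int_B|Df|^n \leq C$. If $u \leq \frac23$ on $B'$, then $f^*\tau$ vanishes on $B$ outside the preimage of the band, and on that preimage $|Df|^n\,dx \leq K\mu$. In both cases $\int_B|f^*\tau|^{n/(n-1)} \leq C$, and \eqref{eq:light} follows from H\"older's inequality.

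  Now let $B_0$ be any ball, rescaled to have radius $1$, and write $A=\mu(B_0)$. Let $\ph$ be a cutoff function which is $1$ on $\frac12B_0$ and supported in $\frac34B_0$. Consider dyadic cubes meeting $\supp\ph$ with side at most a small $\ell_0=\ell_0(n)$. Call such a cube \emph{light} if its circumscribed ball $B$ has $\mu(4B)<\epsi_0$. Since $\mu$ has no atoms, the maximal light cubes cover $\supp\ph$. A maximal light cube of side $\ell<\ell_0$ has a parent which is not light, so there are at most $C\min(\ell^{-n},A)$ of these. Summing \eqref{eq:light} over dyadic $\ell$ gives
  \[\mu(\tfrac12B_0) \leq \left|\int d\ph \wedge f^*\tau\right| \leq C+C\sum_\ell \ell\min(\ell^{-n},A) \leq C\bigl(1+A^{\frac{n-1}{n}}\bigr).\]
  By Lemma \ref{lem:iterate}, $\mu$ is finite. This is the desired contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:betti}]
  The manifold $M$ is the interior of a compact manifold $W$ whose boundary components are the cross-sections $\Sigma_1,\ldots,\Sigma_p$. By Theorem \ref{thm:main}, the map $H^*(W,\partial W) \to H^*(W)$ is zero. So $H^*(W)$ embeds in $H^*(\partial W)$, and by Poincar\'e duality it has half the dimension.

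  By Theorems \ref{thm:cyl} and \ref{thm:closed}, each $\pi_1(\Sigma_i)$ is virtually abelian and $H^*(\Sigma_i \times S^1)$ embeds in $\Lambda^*\RR^n$. Let $e$ be the image of the class of the circle, and consider the induced map
  \[H^*(\Sigma_i) \to \Lambda^*\RR^n/(e) \cong \Lambda^*\RR^{n-1}.\]
  It does not kill the fundamental class, whose product with $e$ is nonzero. By Poincar\'e duality it is injective.
\end{proof}

\section{Construction of branched covers} \label{S:branched}
In this section we work in the PL category, using Whitehead triangulations of smooth manifolds; general position, regular neighborhoods and unknotting are as in \cite{RS}. A PL map $f:X \to W$ between compact $n$-manifolds is \emph{nondegenerate} if $f^{-1}(\partial W)=\partial X$ and $f$ is injective on each simplex of some triangulation. Each $n$-simplex is then \emph{positive} or \emph{negative}, according to whether $f$ preserves its orientation. We call $f$ a \emph{branched cover} if all of them are positive. In that case $f$ is quasiregular, and so is the map obtained by attaching the product of $f|_{\partial X}$ with the identity of $[0,\infty)$.

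\begin{prop} \label{prop:branched}
  For every $n \geq 4$ and $m$ there is a $d_0$ with the following property. Let $W$ be simply connected, and let $f:X \to W$ be nondegenerate with respect to a triangulation in which every point lies in at most $m$ simplices of dimension $n$. Suppose that the $n$-simplices meeting $\partial X$ are positive and that $\deg f \geq d_0$. Then there is a branched cover $X \to W$.
\end{prop}
Results of this type are due to Edmonds \cite{Edm} and Berstein and Edmonds \cite{BE} in dimension $3$, and to Piergallini and Zuddas \cite{PZ} for certain targets in dimension $4$. Our proof has two stages. First we cancel negative sheets against positive ones, using a local form of Alexander's trick \cite{Alex}; this adds handles to $X$. Then we remove the handles by surgeries which can be carried out through branched covers.

\begin{lem} \label{lem:cancel}
  Under the hypotheses of Proposition \ref{prop:branched}, there is a branched cover $X \mathbin{\#} r(S^1 \times S^{n-1}) \to W$ of the same degree as $f$, for some $r \geq 0$.
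\end{lem}
\begin{proof}
  Suppose that $f$ maps a PL ball $\sigma \subset \inte X$ homeomorphically onto its image, reversing orientation, and let $U$ be a regular neighborhood of $f(\sigma)$. We \emph{fold} $\sigma$ by redefining $f$ on its interior as follows. A collar of $\partial\sigma$ is mapped homeomorphically onto $U \setminus \inte f(\sigma)$, preserving orientation. The remaining ball $\Delta$ is mapped homeomorphically onto $U$, reversing orientation. We call $\Delta$ a \emph{negative disk}. The local degree of $f$ is $-1$ in its interior and $0$ on its boundary.

  Start by folding every negative simplex. Now $f$ is positive outside a finite family of disjoint negative disks. We will eliminate these one at a time, without changing $f$ on the others. Throughout the process, $f$ will be locally at most $m'$-to-one, for a constant $m'=m'(n,m)$.

  Let $\Delta$ be a negative disk. Each $y \in f(\Delta)$ has a neighborhood $O_y$ whose preimage is a disjoint union of neighborhoods $O_x$ of the points $x \in f^{-1}(y)$, each mapping properly to $O_y$ with degree at most $m'$. At least $(\deg f)/m'$ of these have positive degree, and if $O_y$ is small enough, then those of positive degree miss all the negative disks.

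  Identify $\Delta$ with a simplex and subdivide it into small pieces $\tau$, each of which touches at most $k=k(n)$ others. Choose open balls $U^+_\tau \supset f(\tau)$ which intersect only when the pieces touch. If the subdivision is fine enough, then each $U_\tau^+$, together with the balls that meet it, lies in a single $O_y$.

  We now choose, one piece at a time, disjoint components $C_\tau$ of the sets $f^{-1}(U_\tau^+)$ which miss all negative disks. When we come to $\tau$, at most $k$ of the previously chosen components lie over balls meeting $U_\tau^+$, and each of them is contained in a single $O_x$. If $\deg f>km'$, then some other $O_x$ has positive degree, and we take $C_\tau$ inside it.

  Next, fold each $\tau$, obtaining a negative disk $\Delta_\tau$ with image $U_\tau \subset U_\tau^+$. Postcompose $f|_{C_\tau}$ with a compactly supported PL homeomorphism of $U_\tau^+$ which expands a tiny ball of regular values to a neighborhood of $U_\tau$. Then $C_\tau$ contains a ball $\Delta'_\tau$ which maps onto $U_\tau$, and near which $f$ is an orientation-preserving homeomorphism. Remove the interiors of $\Delta_\tau$ and $\Delta'_\tau$, and glue the boundaries using $f$. This adds a summand $S^1 \times S^{n-1}$ to the domain. The new map is a local homeomorphism along the glued sphere: one side of the sphere is the collar, which maps into $U_\tau$, and the other side maps to the outside of $U_\tau$.

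  This eliminates $\Delta$ and does not change the degree. The only new points at which $f$ fails to be locally injective lie on the boundaries of the pieces $\tau$, where it is locally at most $(k+2)$-to-one. Since the original negative disks are disjoint, we can take $m'=\max(m,k+2)$.
\end{proof}

\begin{lem} \label{lem:surgery}
  Let $n \geq 4$, let $W$ be simply connected, and let $f:Y \mathbin{\#} (S^1 \times S^{n-1}) \to W$ be a branched cover of degree $d \geq 3$. Then there is a branched cover $Y \to W$ of degree $d$.
\end{lem}
\begin{proof}
  Write $X=Y \mathbin{\#} (S^1 \times S^{n-1})$. We first make the branching simple. We may assume that $f$ is simplicial. An $(n-2)$-simplex not contained in $\partial X$ has a neighborhood which is the join of its boundary with a dual $2$-disk, and on that disk $f$ has the form $z \mapsto z^k$. Replace this map of the disk by one with the same boundary values and $k-1$ simple branch points, and extend by the join. Use distinct branch values for distinct simplices with the same image. Now $f$ is a covering outside a polyhedron $\mathcal B \subset W$ of codimension $2$, and the monodromy around a generic point of $\mathcal B$ is a transposition.

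  Fix a point $y_0 \in \inte W \setminus \mathcal B$ and label its preimages $1,\ldots,d$. Consider a path from $y_0$ to a generic point of $\mathcal B$ which otherwise avoids $\mathcal B$. Exactly two of its lifts, say those starting at $a$ and $b$, end at the same point. Together they form a path from $a$ to $b$, which we call a \emph{V-path}. The corresponding meridian loop in $W \setminus \mathcal B$ lifts at $a$ to a path homotopic to this V-path, at $b$ to one homotopic to its reverse, and at all other points to loops which are nullhomotopic in $X$.

  Let $S_{ab}$ be the set of homotopy classes of V-paths from $a$ to $b$. Then $S_{ba}=S_{ab}^{-1}$, and we have two further properties.
  \begin{enumerate}[(i)]
  \item Every path in $X$ between preimages of $y_0$ is homotopic to a product of V-paths. This is because it can be pushed off $f^{-1}(\mathcal B)$, and $\pi_1(W \setminus \mathcal B)$ is generated by meridians since $W$ is simply connected.
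  \item If $a,b,c$ are distinct, then $S_{ab}S_{bc} \subseteq S_{ac}$. To see this, follow the meridian belonging to the first V-path by the path in $W$ defining the second, and lift at $a$ and at $c$.
  \end{enumerate}
  Since $X$ is connected, these imply that every $S_{ab}$ with $a \neq b$ is nonempty. Choose a V-path from $1$ to each other point, and use these to identify every $S_{ab}$ with a subset of $\pi_1(X)$. By (ii), all these subsets contain the identity. Using (ii) again, together with $d \geq 3$, we see that they are all equal and form a subgroup. By (i), this subgroup is $\pi_1(X)$.

  In particular, there are two V-paths from $1$ to $2$ whose union is freely homotopic to the circle $S^1 \times \{\mathrm{pt}\}$ in the second summand of $X$. By general position, the two defining paths in $W$ form an embedded arc with both ends on $\mathcal B$, and the two V-paths form an embedded circle $c$ over it. A regular neighborhood $U$ of the arc meets $\mathcal B$ in two unknotted $(n-2)$-disks. The component of $f^{-1}(U)$ containing $c$ is the double cover of $U$ branched over these disks, which is a neighborhood $S^1 \times D^{n-1}$ of $c$.

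  This double cover has the following model. Let $\iota$ be the involution of $D^2 \times D^{n-1}$ which reverses one coordinate in each factor. The quotient of the boundary sphere
  \[(S^1 \times D^{n-1}) \cup (D^2 \times S^{n-2})\]
  by $\iota$ is a sphere, and the quotient of the first piece is $U$. So the quotient of the second piece is a ball with the same boundary, which we also identify with $U$. Replacing $S^1 \times D^{n-1}$ by $D^2 \times S^{n-2}$ therefore gives a branched cover of $W$ of degree $d$, whose domain is obtained from $X$ by surgery on $c$.

  As $n \geq 4$, the circle $c$ is isotopic to $S^1 \times \{\mathrm{pt}\}$. Surgery on that circle in $S^1 \times S^{n-1}$ gives $S^n$ for any framing, since a change of framing extends over the complementary copy of $S^1 \times D^{n-1}$. So the new domain is PL homeomorphic to $Y$.
\end{proof}

Proposition \ref{prop:branched} follows by applying Lemma \ref{lem:cancel} once and Lemma \ref{lem:surgery} $r$ times.

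\section{Classification results}

\subsection{Spherical ends and the Picard theorem}
By a \emph{sphere with holes} we mean the complement in $S^n$ of the interiors of finitely many disjoint PL balls, possibly none.
\begin{lem} \label{lem:holes}
  Let $W$ be a compact simply connected manifold of dimension $n \geq 4$, and let $f_0:X_0 \to W$ be a map of positive degree from a sphere with holes which restricts to a branched cover $\partial X_0 \to \partial W$. Then $W$ has a branched cover by a sphere with holes.
\end{lem}
\begin{proof}
  After a homotopy, $f_0$ is a product on a collar of the boundary, and by general position it is nondegenerate, with positive simplices near the boundary. If there are no negative simplices, we are done.

  Otherwise, since the degree is positive, we can subdivide so that there are disjoint interior simplices $\Delta^-$ and $\Delta^+$, one negative and one positive, with the same image. Take $k$ copies of $X_0$. For $1 \leq i<k$, remove the interior of $\Delta^-$ from the $i$th copy and that of $\Delta^+$ from the next, and glue the boundaries using $f_0$. The result is a nondegenerate map of degree $k\deg f_0$ from a sphere with holes, and the number of simplices at each point is bounded independently of $k$. For large $k$, Proposition \ref{prop:branched} applies.
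\end{proof}
In particular, every rationally spherical manifold of dimension at least $2$ has a branched cover by a sphere. In dimension at least $4$, this follows from the lemma, because the rational Hurewicz theorem gives a map of positive degree from the sphere to the universal cover. In dimensions $2$ and $3$, the universal cover is itself a sphere, in the latter case by the Poincar\'e conjecture.

\begin{proof}[Proof of Theorem \ref{thm:spherical}]
  Clearly (ii) implies (i). Assume (i). The boundary components of $\widetilde W$ are closed rational homology spheres, and each gives an end of the interior. If $\pi_1(W)$ were infinite, there would be infinitely many of them, contradicting Theorem \ref{thm:ends}. So $\widetilde W$ is compact. For $0<j<n-1$, the boundary has no cohomology in degree $j$, and so $H^j(\widetilde W,\partial\widetilde W) \to H^j(\widetilde W)$ is onto. This map is zero by Theorem \ref{thm:main}, which gives (iii).

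  Now assume (iii). We may replace $W$ by $\widetilde W$. We claim that $W$ has a branched cover by a sphere with holes. For $n=3$, it is itself a sphere with holes by the Poincar\'e conjecture, so let $n \geq 4$. Choose a branched cover $g_i:S^{n-1} \to \Sigma_i$ of each boundary component, of degree $d_i$. For a common multiple $q$ of the $d_i$, consider the element
  \[\gamma=\sum_i \frac{q}{d_i}[g_i] \in \pi_{n-1}(W).\]
  Its Hurewicz image is $q[\partial W]=0$. By (iii) and the rational Hurewicz theorem, $\gamma$ has finite order, so after replacing $q$ by a multiple we have $\gamma=0$. This means that the disjoint union of $q/d_i$ copies of each $g_i$ extends to a map from a sphere with holes to $W$, of degree $q$. The claim follows from Lemma \ref{lem:holes}.

  Attach cylindrical ends to the domain and target of this branched cover. The domain becomes quasiconformally equivalent to the round sphere minus a finite set, which is quasiregularly elliptic by Theorem \ref{thm:DP}. Composing the maps gives (ii).
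\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:picard}]
  Let $F \subset N$ be finite and nonempty, and let $W$ be the complement of small open balls around its points. Then $N \setminus F$ is quasiconformally equivalent to $W$ with cylindrical ends attached. Condition (iii) of Theorem \ref{thm:spherical} holds for $W$ exactly when the universal cover of $N$ is a closed rational homology sphere.
\end{proof}

\subsection{Dimension four}
\begin{repthm}{thm:4D}
  Let $M$ be a simply connected open $4$-manifold with a single end, which is cylindrical with cross-section $\Sigma$. Then $M$ is quasiregularly elliptic if and only if its intersection form is zero and $\Sigma$ is finitely covered by $S^3$, $S^2 \times S^1$ or $T^3$.
\end{repthm}
\begin{proof}
  The first condition is necessary by Theorem \ref{thm:main}. By Corollary \ref{cor:betti}, $\pi_1(\Sigma)$ must be virtually abelian, and so the second condition is necessary by geometrization.

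  For the converse, write $M$ as a compact manifold $W$ with boundary $\Sigma$, together with a cylindrical end. We will fold $T^3 \times \RR$ onto $M$, sending both of its ends to the end of $M$. The hypothesis on $\Sigma$ gives a branched cover $g:T^3 \to \Sigma$. Let $g'=g \circ (-\id)$. Since $-\id$ reverses the orientation of $T^3$, the maps $g'$ and $g$ together define a branched cover $\partial(T^3 \times [0,1]) \to \Sigma$. We claim that they are homotopic in $W$, after passing to a finite cover of $T^3$.

  The manifold $W$ is homotopy equivalent to a wedge of $2$-spheres, so Whitehead products span a subgroup of finite index in $\pi_3(W)$. Since $-\id$ acts trivially on $H^2(T^3;\mathbb Z)$, the maps $g$ and $g'$ define the same class $a \in H^2(T^3;\pi_2(W))$, and so they are homotopic in $W$ on the $2$-skeleton. The obstruction to extending such a homotopy is an element
  \[\delta \in H^3(T^3;\pi_3(W))=\pi_3(W).\]
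  By Whitney's classification \cite{Whi}, changing the homotopy by a class $\xi \in H^1(T^3;\pi_2(W))$ changes $\delta$ by $\pm[\xi \smile a]$, where the coefficients are paired by the Whitehead product.

  Since the intersection form is zero, $H_2(\Sigma;\QQ) \to H_2(W;\QQ)$ is onto. Since $g$ has nonzero degree, so is $H_2(T^3;\QQ) \to H_2(W;\QQ)$. By Poincar\'e duality in $T^3$, the elements $[\xi \smile a]$ therefore form a subgroup of finite index in $\pi_3(W)$. So $q\delta=[\xi \smile a]$ for some $\xi$ and some integer $q>0$. Precomposing with multiplication by $q$ on $T^3$ replaces $\delta$ by $q^3\delta$ and $a$ by $q^2a$. As $q^3\delta=[\xi \smile q^2a]$, the obstruction can now be removed. This proves the claim.

  We have obtained a map $T^3 \times [0,1] \to W$ of positive degree which is a branched cover on the boundary. Make it a product near the boundary and nondegenerate. Precomposing with finite covers of $T^3$ increases the degree without changing the local structure of the triangulation. So by Proposition \ref{prop:branched}, there is a branched cover $T^3 \times [0,1] \to W$. Attaching cylindrical ends gives a nonconstant quasiregular map $\RR^4 \to T^3 \times \RR \to M$.
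\end{proof}

\section{Ellipticity of punctured manifolds}
Finally, we prove Proposition \ref{prop:punctured}. A Lipschitz map can avoid a point $p$ by pushing its preimages off to infinity along thin tubes. The map may become arbitrarily complicated inside the tubes, but this costs nothing, because we can squeeze their images toward $p$.

\begin{proof}[Proof of Proposition \ref{prop:punctured}]
  Let $f:\RR^n \to N$ witness the ellipticity of $N$. By Stokes' theorem, a Lipschitz homotopy $\RR^n \times [0,1] \to N$ changes the integral of the volume form over $B(0,R)$ by $O(R^{n-1})$. So it is enough to deform $f$ by such a homotopy to a map which misses $F$.

  By simplicial approximation, we may assume that $f$ is simplicial on a periodic triangulation of $\RR^n$, and that the points of $F$ lie in the interiors of $n$-simplices of $N$. Then $f^{-1}(F)$ is discrete. Choose disjoint coordinate balls $O_p$ centered at the points $p \in F$. Since $n \geq 3$, there are disjoint, connected, unbounded graphs $\Gamma_p \subset \RR^n$, with finitely many local shapes, such that $\Gamma_p \cap f^{-1}(F)=f^{-1}(p)$; one can use perturbed copies of the dual $1$-skeleton.

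  The manifold $N \setminus F$ is simply connected. Hence we can homotope $f$ near $\Gamma_p$, without changing it near $f^{-1}(F)$ or creating new preimages of $F$, until it maps a uniform neighborhood $X_p$ of $\Gamma_p$ into $O_p$. Only finitely many local homotopies are needed, so this is a Lipschitz homotopy.

  Let $X'_p \subset X_p$ be a thinner regular neighborhood of $\Gamma_p$, at positive distance from $\partial X_p$, and identify $O_p$ with the unit ball. The only obstruction to extending $f|_{\partial X'_p}$ to a map $X'_p \to O_p \setminus \{0\}$ lies in $H^n(X'_p,\partial X'_p;\mathbb Z)$. This group is zero because $X'_p$ is connected and noncompact. So there is a locally Lipschitz map $g:X_p \to O_p \setminus \{0\}$ which agrees with $f$ outside $X'_p$.

  Choose a $1$-Lipschitz function $\rho:X_p \to (0,1]$ so small that $\rho|Dg| \leq 1$ almost everywhere, and a Lipschitz function $\chi:X_p \to [0,1]$ which is $0$ on $X'_p$ and $1$ near $\partial X_p$. The map $\max(\chi,\rho)\,g$ is Lipschitz, misses $p$, and agrees with $f$ near $\partial X_p$. It is joined to $f$ by the linear homotopy in $O_p$. Making this change for each $p \in F$ completes the proof.
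\end{proof}

\end{document}
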